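\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\ep}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\N}{\mathbf{N}}
\renewcommand{\L}{\mathcal{L}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Gravity waves behind obstacles of finite size]{Steady Gravity Waves behind Obstacles of Finite Size at Low Froude Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

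\begin{document}

\begin{abstract}
We study the steady two-dimensional flow of a stream with a free surface past fixed submerged obstacles. For an arbitrary bed and any finite collection of submerged bodies, with no restriction on their size, we prove that the full nonlinear problem has a solution at every sufficiently small Froude number. The flow is uniform far upstream and converges far downstream to an exponentially small Stokes wave. For flow over a step we determine the height of this wave up to a constant factor. In particular it never vanishes, although it is absent from every term of the classical low-speed expansion.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The ``wave resistance'' problem}
A slow stream is calm in front of an obstacle and carries a train of stationary waves behind it. These waves account for the drag exerted by an ideal fluid, and their computation is one of the oldest problems of ship hydrodynamics. We consider the two-dimensional irrotational problem in finite depth, without surface tension.

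Choose units so that the speed and depth far upstream equal one, with the surface there at $y=0$. Let $\ep$ be the square of the Froude number. The \emph{bed} is a simple Lipschitz curve in $\{y<0\}$, not necessarily a graph, which coincides with $y=-1$ for $x\ll0$ and with $y=-h$ for $x\gg0$. Let $\mathcal D$ be the region between the bed and the line $y=0$. The \emph{bodies} are finitely many disjoint closed Lipschitz Jordan domains in $\mathcal D$; there may be none. We seek a surface $y=\eta(x)$ and a bounded stream function $\psi$ such that
\be\label{WW}
\left\{\begin{aligned}
&\Delta\psi=0\text{ in the fluid},\qquad \psi=-1\text{ on the bed},\\
&\psi\text{ is constant on each body, with no circulation about it},\\
&\psi=0\quad\text{and}\quad|\nabla\psi|^2+2\eta/\ep=1\quad\text{on }y=\eta(x),\\
&\eta(x)\to0\text{ as }x\to-\infty.
\end{aligned}\right.
\ee
We write $z=x+iy$ and denote the complex velocity by $f'=\psi_y+i\psi_x$.

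The linearized problem is well understood \cite{KMV}, and solutions of \eqref{WW} have been computed for many shapes \cite{FS,KB}. Existence is delicate for subcritical streams, because the solution does not decay and the wavelength of its tail depends on the unknown amplitude. Beale \cite{B80} overcame this for a weak pressure disturbance. Small bumps were treated by Nalimov \cite{Na} and, near the critical speed, by Mielke \cite{Mi} and Kirchg\"assner \cite{Ki}. Pagani and Pierotti \cite{PP} treated thin bodies. All of these results perturb a uniform stream and need the disturbance to be small. We know of no existence theorem for subcritical flow past a prescribed obstacle of finite size.

\subsection{Slowing the stream down}
For a large obstacle the natural small parameter is $\ep$. As $\ep\to0$ the surface should flatten, and $f'$ should approach the velocity $f_0'$ of the flow beneath a rigid lid at $y=0$. Corrections can be computed to every order in $\ep$. Ogilvie \cite{Og} pointed out that none of them contains any waves, an observation known as the \emph{low-speed paradox}.

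The accepted explanation is that the waves are exponentially small. Chapman and Vanden-Broeck \cite{CV} computed them for flow over a step by formal exponential asymptotics, and that method has since been applied to ship hulls \cite{TCV} and many other configurations. These calculations presuppose that a solution exists. In this paper we construct the solution and prove that the waves are present, with the size that the formal theory predicts.

\subsection{Formal computations and the main results}
Let $\St=\{-1<\Im w<0\}$, and let $\Z:\St\to\mathcal D$ be a conformal map which preserves the two ends. It extends across $\R$ by reflection, and $\Z'$ tends to $1$ and $h$ at the ends at the rate $e^{-\pi|\Re w|}$.

Our unknown is a real function $v(\xi)$ which decays as $\xi\to-\infty$. Let $F$ be the holomorphic function in $\St$ which is real on $\Im w=-1$, tends to zero at the left end, and has imaginary part $\ep v$ on $\R$. On the real line,
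\[
F=\ep\,\Cc v+i\ep v,\qquad F'=\ep\K v+i\ep v',\qquad \Cc v:=\int_{-\infty}^\xi\K v,
\]
where $\K$ is the Fourier multiplier with symbol $k\coth k$. If $F'$ is small, then
\[
z(w):=\Z(w+F(w))
\]
maps $\St$ conformally onto the region between the bed and a graph. The linear conditions in \eqref{WW} now determine a flow in $\St$. Let $Q[\ep v](\xi)$ be its speed on the real axis of the $w$-plane; if there are no bodies then $Q\equiv1$. Only Bernoulli's law remains, and it reads
\be\label{G}
\G(v):=\log|z'|+\tfrac12\log\left(1-2\ep^{-1}\Im z\right)-\log Q[\ep v]=0\quad\text{on }\R.
\ee

Put $u_0:=Q[0]/\Z'$, the speed along the rigid lid. At $\ep=0$ equation \eqref{G} is algebraic, with solution $v_0:=(1-u_0^2)/(2\Z')$. The leading part of its linearization is
\[
\ep\K-a_0,\qquad a_0:=\Z'/u_0^2>0.
\]
The low-speed expansion treats $\ep\K$ as small. This fails at the frequency $k\approx a_0(\xi)/\ep$, where the symbol vanishes.

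Johnson and Wright \cite{JW} met a similar high-frequency resonance in the gravity-capillary Whitham equation. Following Beale \cite{B91}, they added an exact periodic solution to their ansatz and let the solvability condition at the resonant frequency determine its amplitude. We use the same idea to prove the following.

\begin{theorem}\label{main}
Steady flows past obstacles of arbitrary size exist when the stream is slow. Specifically, fix the bed and the bodies. There exist $\ep_0,T,C>0$ such that \eqref{WW} has a solution for every $\ep\in(0,\ep_0]$, with the following properties.
\begin{enumerate}[(i)]
\item $|\eta(x)-\frac\ep2(1-f_0'(x)^2)|\le C\ep^2$ for all $x$, and $\eta\to0$ exponentially as $x\to-\infty$.
\item There is a periodic, possibly flat, Stokes wave $\eta_+$ over the bed $y=-h$ such that $\eta-\eta_+\to0$ exponentially as $x\to+\infty$.
\item The height $\mathcal H_\ep:=\max\eta_+-\min\eta_+$ satisfies $\mathcal H_\ep\le Ce^{-T/\ep}$.
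\end{enumerate}
The solution is unique in the following sense. There is an integer $j$ such that, for every large $K$ and all $\ep\le\ep_0(K)$, it is the only solution of \eqref{G} with
\be\label{class}
|v^{(i)}(\xi)|\le K\min(1,e^\xi)\qquad(\xi\in\R,\ 0\le i\le j).
\ee
\end{theorem}

By a \emph{step} we mean a bed with $h\ne1$ made of two horizontal half-lines and a straight ramp, inclined to the horizontal at an angle $\pi\sigma$ with $0<\sigma\le1/2$.

\begin{theorem}\label{step}
A step always makes waves when the stream is slow. Specifically, let the bed be a step and suppose there are no bodies. There exists $C>0$ such that, for all sufficiently small $\ep$,
\[
C^{-1}\le \mathcal H_\ep\Big/\Big(\ep^{\frac{1-3\sigma}{1+3\sigma}}\,e^{-\min(1,h^3)/\ep}\Big)\le C.
\]
\end{theorem}

For a vertical step the power of $\ep$ is $-1/5$. The exponent $\min(1,h^3)/\ep$ is the inverse square of the Froude number on the shallow side.

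\begin{remark}
Section \ref{S:exist} follows the plan of \cite{B91,JW}. The main new difficulty is that the resonant frequency varies along the stream by an amount of order $1/\ep$, so the principal part of the linearization is not a Fourier multiplier. In Section \ref{S:size} we continue Bernoulli's law into the fluid as an ordinary differential equation, a device due to Lewy \cite{Le}; see also \cite{Ta}. The coordinate $s$ used there is, up to normalization, the ``singulant'' of \cite{CV,TCV}, and the convolution equation \eqref{volterra} is a counterpart of the recurrence relations in those papers. Passing from an inner equation to a convolution equation is a standard step in exponential asymptotics; see, for instance, \cite{OPB}.
\end{remark}

\section{Conventions}

\subsection{Functions on $\R$}
For $q>0$ let $H^r_q$ and $\vec H^r_q$ be the spaces with norms
\[
\|g\|_{r,q}:=\|\cosh^q(\xi)g\|_{H^r}\quad\text{and}\quad\|g\|_{\vec H^r_q}:=\|e^{-q\xi}g\|_{H^r}.
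\]
Elements of $\vec H^r_q$ decay upstream but may grow downstream. We also put
\[
\|g\|_{r,*}:=\|g\|_{\vec H^r_{1/2}}+\sup_{l\in\mathbb Z}\|g\|_{H^r(l,l+1)}.
\]
We fix a smooth function $\chi$ with $\chi=0$ for $\xi\le-1$ and $\chi=1$ for $\xi\ge0$.

\subsection{Fourier analysis}
We write $\hat g(k)=\int ge^{-ik\xi}d\xi$ and $D=-i\partial_\xi$. A Fourier multiplier acts on $\vec H^r_q$ through the values of its symbol on the line $\Im k=-q$. In particular $\Cc=-i\coth D$ is bounded on $\vec H^r_q$ for $0<q<\pi$.

Away from the origin the convolution kernel of $\K$ is smooth and $\O(e^{-\pi|\xi|})$. Hence $\K$ is bounded, with the loss of one derivative, in all of the norms above when $q<\pi$. It also acts on functions of polynomial growth, and $|\Cc g|\le C(1+|\xi|)\|g\|_{2,*}$.

\subsection{Big $C$ notation}
Throughout, $\ep$ is sufficiently small. The constants $c,C>0$, and those implied by $\O$, may depend on the obstacles and on regularity indices but never on $\ep$. We write $X\asymp Y$ if $cY\le X\le CY$.

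\section{The low-speed expansion}

The bodies enter \eqref{G} only through $Q$, whose dependence on $v$ is very mild.

\begin{lemma}\label{L:Q}
There is an open set $\U$, with compact closure in $\St$, such that $Q$ depends only on $F|_{\U}$. For every $r$, the map $F\mapsto Q-1$ is smooth from a neighborhood of zero in $H^\infty(\U)$, the space of bounded holomorphic functions on $\U$, into $H^r_3$. The complex velocity in the $w$-plane has the same properties in a layer along $\R$. Finally, $\inf Q[0]>0$.
\end{lemma}

The proof is in the Appendix. The map $v\mapsto F|_{\U}$ has an exponentially decaying symbol, so its norm on $\vec H^{-r}_q$ is $\O(\ep)$ for every $r$.

We may write
\[
\G(v)=\Psi(\xi+\ep\Cc v,\,v,\,\ep\K v,\,\ep v')-\log Q[\ep v],
\]
where
\begin{multline*}
\Psi(X,v,\alpha,\beta):=\tfrac12\log\big((1+\alpha)^2+\beta^2\big)+\log|\Z'(X+i\ep v)|\\
+\tfrac12\log\Big(1-2v\int_0^1\Re\Z'(X+it\ep v)\,dt\Big).
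\end{multline*}
This function is smooth in all its arguments and in $\ep$, including at $\ep=0$. As $X\to\pm\infty$ it converges with all its derivatives, at the rate $e^{-\pi|X|}$, to functions $\Psi_\pm$ which do not depend on $X$. The derivative of $\G$ is
\be\label{DG}
\G'(v)\dot v=\Psi_v\dot v+\ep\left(\Psi_\alpha\K\dot v+\Psi_\beta\dot v'+\Psi_X\Cc\dot v-\M\dot v\right),
\ee
where $\M$ is the derivative of $\log Q$ at $\ep v$.

The problem far downstream is
\[
\G_+(v):=\Psi_+(v,\ep\K v,\ep v')=0.
\]
Its constant solutions satisfy $h^2(1+\ep v)^2(1-2hv)=1$. Let $v_+$ be the one with $v_+=v_0(+\infty)+\O(\ep)$.

\begin{lemma}\label{L:exp}
(a) Let $r\ge1$, and suppose that $\|v\|_{r+1,*}\le C$ and $\|v-v_0\|_{r,*}\le C\ep$. Then $\G'(v)+a_0$ has norm $\O(\ep)$ from $H^{r+1}_2$ to $H^r_2$, and also from $\|\cdot\|_{r+1,*}$ to $\|\cdot\|_{r,*}$.

(b) For every $N$ there is a function $v_a$ such that, for all $r$,
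\[
\|v_a-\chi v_+\|_{r,2}\le C,\qquad\|v_a-v_0\|_{r,*}\le C\ep,\qquad\|\G(v_a)\|_{r,2}\le C\ep^{2N}.
\]
\end{lemma}

The proof is in the Appendix. The function $v_a$ is the truncated low-speed expansion.

\section{Flows with a wave train}\label{S:exist}

In this section we prove all of Theorem \ref{main} except part (iii).

\subsection{The obstruction to a localized correction}
Put $\L:=\G'(v_a)$ and $\L_+:=\G_+'(v_+)$. By \eqref{DG},
\be\label{L}
\L=\Psi_\alpha\L_1,\qquad\L_1=\ep\K-a+\ep^2b_1\partial_\xi+\ep b_2\Cc-\ep\M_1,
\ee
where $\Psi_\alpha=1+\O(\ep)$ and $\M_1=\M/\Psi_\alpha$. The coefficients are real and smooth, and $a=a_0+\O(\ep)\ge c$. The functions $b_1$ and $b_2$, and the differences between $a$ or $\Psi_\alpha$ and their limits at $\pm\infty$, are $\O(e^{-2|\xi|})$ with all derivatives. It follows that
\be\label{LL}
\L-\L_+:\vec H^r_1\to H^{r-1}_1\quad\text{is bounded, uniformly in }\ep.
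\ee

The operator $\L_+$ is the multiplier with symbol
\[
l_+(k)=\frac{\ep k\coth k-a_+}{1+\ep v_+},\qquad a_+=h^3(1+\ep v_+)^3.
\]
In the strip $|\Im k|\le1$ this symbol has exactly two zeros $\pm k_+$. They are real and simple, and $\ep k_+=h^3+\O(\ep)$.

Suppose that we look for a solution $v_a+R$ with $R$ localized. We must then solve equations of the form $\L R=g$, that is, $\L_+R=\tilde g$ with $\tilde g:=g+(\L_+-\L)R$. Taking Fourier transforms gives the condition $\hat{\tilde g}(k_+)=0$, and there is no free parameter with which to meet it.

\subsection{Beale's ansatz}
The missing parameter is the amplitude of a periodic wave. Our wave lives downstream only and the problem has no symmetry, so the amplitude is a complex number $A$. Put $\Phi_A^0(\xi):=\Re(Ae^{ik_+\xi})$. We need the classical Stokes waves, with bounds that are uniform in $\ep$.

\begin{lemma}\label{L:stokes}
Fix $r$. For $|A|\le c$ there are solutions
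\[
v_++\Phi_A,\qquad\Phi_A(\xi)=\mathsf p_{|A|}(k_{|A|}\xi+\arg A),
\]
of $\G_+=0$ which depend continuously on $A$ in $C^r_{\rm loc}$. The function $\mathsf p_{|A|}$ is $2\pi$-periodic, and
\[
\|\mathsf p_{|A|}-|A|\cos\|_{C^r}\le C|A|^2,\qquad\ep\,|k_{|A|}-k_+|\le C|A|.
\]
\end{lemma}

We look for a solution of the form
\be\label{ansatz}
v=v_a+R+\chi\Phi_A,\qquad R\in H^r_1,\quad A\in\C.
\ee
The equation $\G(v)=0$ is equivalent to
\be\label{fixed}
\L(R+\chi\Phi_A^0)=\N(R,A):=\L(R+\chi\Phi^0_A)-\G(v_a+R+\chi\Phi_A).
\ee
Because $v_++\Phi_A$ is an exact solution downstream, $\N$ is localized.

\begin{lemma}\label{L:quad}
For $r\ge2$ there exists $n=n(r)$, independent of $N$, such that if $\|R\|_{r,1}+|A|\le\ep^n$ then
\[
\|\N(R,A)+\G(v_a)\|_{r-1,1}\le C\ep^{-n}(\|R\|_{r,1}+|A|)^2.
\]
\end{lemma}

Lemmas \ref{L:stokes} and \ref{L:quad} are proved in the Appendix.

\subsection{The linear problem}
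The residual $\G(v_a)$ can be made smaller than any given power of $\ep$, so a polynomial bound on the inverse of $\L$ is enough.

\begin{proposition}\label{P:lin}
For $r\ge1$ there exists $n=n(r)$, independent of $N$, with the following properties.
\begin{enumerate}[(i)]
\item For $q\in\{1/2,1\}$, the map $\L:\vec H^r_q\to\vec H^{r-1}_q$ is bijective and $\|\L^{-1}\|\le C\ep^{-n}$.
\item If $g\in H^{r-1}_1$, then $\L^{-1}g=R+\chi\Phi_A^0$, where $(R,A)$ depends linearly on $g$ and
\[
\|R\|_{r,1}+|A|\le C\ep^{-n}\|g\|_{r-1,1}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\|\cdot\|_{(i)}$ for the norm of $\vec H^i_q$. Call an operator \emph{smoothing} if it is bounded from $\vec H^{-i}_q$ to $\vec H^i_q$ for every $i$, uniformly in $\ep$. By Lemma \ref{L:Q}, $\M_1$ is smoothing.

\emph{Reduction to an ordinary differential equation.} Let $\Pi:=\frac12(1+\tanh D)$. For real $g$ we have $2\Re\Pi g=g$, and therefore
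\be\label{cancel}
\Re\,[a,\Pi]g=0.
\ee
If $b$ is bounded with all its derivatives, then the kernel of $[b,\Pi]$ is a constant multiple of
\[
\frac{b(\xi)-b(\xi')}{\sinh(\pi(\xi-\xi')/2)},
\]
so this commutator is smoothing. So are
\[
(\K-D)\Pi=\frac{D}{\sinh2D}\quad\text{and}\quad(\Cc+i)\Pi=\frac{-i}{\sinh2D}.
\]
Put $\ell:=-a+\ep\ell_1$, where $\ell_1:=(1+i\ep b_1)D-ib_2$. Then \eqref{L} gives
\be\label{intertwine}
\L_1\Pi=\Pi\ell-[a,\Pi]+\ep\mathcal S,\qquad\Pi\L_1=\ell\Pi+[a,\Pi]+\ep\tilde{\mathcal S},
\ee
with $\mathcal S$ and $\tilde{\mathcal S}$ smoothing.

The equation $\ell U=g$ reads
\[
U'=\frac{i(a+i\ep b_2)}{\ep(1+i\ep b_1)}\,U+\frac{ig}{\ep(1+i\ep b_1)}.
\]
The real part of the coefficient of $U$ is $\O(|b_1|+|b_2|)$, which is integrable. Hence $\ell$ is injective on $\vec H^0_q$, and the solution obtained by integrating from $-\infty$ satisfies $|U(\xi)|\le C\ep^{-1}\int_{-\infty}^\xi|g|$. Using the equation to estimate derivatives, we get
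\be\label{ell}
\|\ell^{-1}g\|_{(0)}\le C\ep^{-1}\|g\|_{(0)},\qquad\|\ell^{-1}g\|_{(r)}\le C\ep^{-r-1}\|g\|_{(r-1)}.
\ee

\emph{Surjectivity.} Let $g$ be real and put $U:=\ell^{-1}g$, so that $U=-g/a+\ep a^{-1}\ell_1U$. This identity and \eqref{ell} give $\|U\|_{(-1)}\le C\|g\|_{(0)}$. Using the identity again gives $\|U+g/a\|_{(-2)}\le C\ep\|g\|_{(0)}$. Since $\L_1$ is a real operator, \eqref{intertwine} and \eqref{cancel} yield
\[
\L_1(2\Re\Pi U)=g+Eg,\qquad Eg:=2\Re\big(\ep\mathcal SU-[a,\Pi](U+g/a)\big).
\]
We have $\|Eg\|_{(r-1)}\le C\ep\|g\|_{(0)}$. A Neumann series now provides a right inverse of norm $\O(\ep^{-r-1})$.

\emph{Injectivity.} Suppose that $u$ is real and $\L_1u=0$. By \eqref{intertwine}, $\ell\Pi u=g$ with $g:=-[a,\Pi]u-\ep\tilde{\mathcal S}u$, and $\|g\|_{(2)}\le C\|u\|_{(0)}$. Apply $\ell^{-1}$ to the identity
\[
\ell\big(-g/a-\ep a^{-1}\ell_1(g/a)\big)=g-\ep^2\ell_1a^{-1}\ell_1(g/a)
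\]
and use \eqref{ell}. This gives $\|\Pi u+g/a\|_{(0)}\le C\ep\|u\|_{(0)}$. Taking real parts and using \eqref{cancel}, we find $\|u\|_{(0)}\le C\ep\|u\|_{(0)}$. Thus $u=0$, which proves (i).

\emph{The amplitude.} Let $g\in H^{r-1}_1$ and $u:=\L^{-1}g$. By \eqref{LL}, $\L_+u=\tilde g$ with $\tilde g\in H^{r-1}_1$, and the norm of $\tilde g$ is polynomially bounded. For $|\Re k|\ge c/\ep$ the function $k\coth k$ is exponentially close to $\pm k$. It follows that $|l_+(k)|\ge c\ep^2(1+|k|)$ on the lines $\Im k=\pm1$, and that $l_+'(k_+)\asymp\ep$.

Move the contour in the inversion formula for $u$ from $\Im k=-1$ to $\Im k=1$. The residues give
\[
u=\tilde u+\Phi^0_A,\qquad A=\frac{2i\,\hat{\tilde g}(k_+)}{l_+'(k_+)},\qquad\|e^{\xi}\tilde u\|_{H^r}\le C\ep^{-2}\|\tilde g\|_{r-1,1}.
\]
Part (ii) follows with $R:=(1-\chi)u+\chi\tilde u$.
\end{proof}

The formula for $A$ shows how the ripple absorbs the failure of the solvability condition.

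\subsection{Nonlinear solvability}\label{S:nonlin}
Fix $r\ge6$. Let $n$ be large enough for both Lemma \ref{L:quad} and Proposition \ref{P:lin}, and take $N:=2n+r+8$. Consider the ball
\be\label{ball}
\|R\|_{r,1}+|A|\le\ep^N.
\ee
Send $(R,A)$ to the pair which Proposition \ref{P:lin}(ii) associates with $g=\N(R,A)$. The image has norm at most $C\ep^{2N-2n}\le\ep^N$, so the ball is mapped into itself.

The map is weakly continuous. Indeed, suppose that $R_l\rightharpoonup R$ and $A_l\to A$ in the ball. Then $\N(R_l,A_l)$ is bounded in $H^{r-1}_1$ and converges locally uniformly to $\N(R,A)$, so it converges weakly. The Schauder--Tychonoff theorem gives a fixed point. By \eqref{fixed}, the function \eqref{ansatz} then solves \eqref{G}.

This solution has $F'=\O(\ep)$ throughout $\St$, so it defines a solution of \eqref{WW}. Part (i) of Theorem \ref{main} follows from $v=v_0+\O(\ep)$ and the decay of $v$ upstream.

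Downstream, $v-v_+-\Phi_A$ decays exponentially. Let $F_+$ be the holomorphic function associated with $v_++\Phi_A$. Then $z(w)-h(w+F_+(w))$ converges exponentially to a real constant. This proves part (ii), with
\be\label{height}
\mathcal H_\ep\asymp\ep|A|.
\ee

It remains to prove uniqueness. Put $j:=n(2)+5$, with $n(2)$ as in Proposition \ref{P:lin}, and let $v_a$ be an expansion with $N\ge j$. Suppose that $v$ solves \eqref{G} and satisfies \eqref{class}. Equation \eqref{G} can be written as
\[
v=\frac{1-Q^2/|z'|^2}{2\int_0^1\Re\Z'(X+it\ep v)\,dt},\qquad X=\xi+\ep\Cc v,
\]
which shows that $\|v-v_0\|_{j-1,*}\le C\ep$. Applying Lemma \ref{L:exp}(a) on the segment from $v_a$ to $v$ gives
\[
\|v-v_a\|_{i,*}\le C\ep\|v-v_a\|_{i+1,*}+C\ep^{2N}\qquad(2\le i\le j-2).
\]
Hence $\|v-v_a\|_{2,*}\le C\ep^{j-2}$.

By \eqref{DG}, the operator $\G'(v_a+V)-\L$ has norm $\O(\|V\|_{2,*})$ from $\vec H^2_{1/2}$ to $\vec H^1_{1/2}$. The linear growth of $\Cc V$ does no harm here, because the $X$-derivatives of $\Psi$ decay exponentially. If $v$ and $\tilde v$ are two solutions satisfying \eqref{class}, then Proposition \ref{P:lin}(i) gives
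\[
\|v-\tilde v\|_{\vec H^2_{1/2}}\le C\ep^{j-2-n(2)}\|v-\tilde v\|_{\vec H^2_{1/2}},
\]
and so $v=\tilde v$. The solution constructed above with $r=j+1$ satisfies \eqref{class} when $K$ is large. We work with this solution from now on.

\section{The size of the wave train}\label{S:size}

So far we know only that $A$ is smaller than a high power of $\ep$. We now prove Theorem \ref{main}(iii) and Theorem \ref{step} together.

\subsection{Bernoulli's law inside the fluid}
Along the free surface $f'\,dz$ is real, so $d\bar z/dz=f'^2/|f'|^2$. Bernoulli's law says that $\ep|f'|^2=\ep+i(z-\bar z)$. Differentiating it along the surface, we obtain
\[
\frac{d}{dz}\big(\ep|f'|^2\big)=i\left(1-\frac{f'^2}{|f'|^2}\right).
\]
Introduce the coordinate $s:=\int dz/f_0'^2$, taken to be real on the lid. Put
\[
m:=\frac{|f'|^2}{f_0'^2},\qquad J:=\frac{f'^2}{f_0'^2},\qquad P:=\frac{d}{ds}\log f_0'^2 .
\]
Primes on $m$, $J$ and $P$ denote derivatives in $s$. Along the surface $m$ solves
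\be\label{ode}
\ep m'=\Lambda(s,m):=i\left(1-\frac Jm\right)-\ep Pm.
\ee
The coefficients $J$ and $P$ are holomorphic in the fluid, so \eqref{ode} can also be solved below the surface.

Let $L:=\ep^{-2}$. Given $T>0$, put $s_c:=-iT$ and $\varrho(s):=\ep/|s-s_c|$.

\begin{lemma}\label{L:strip}
The free surface is a graph $\Im s=\gamma(\Re s)$. There exist $T,\kappa>0$ and $p\ge0$, independent of $\ep$, such that the inverse function $z(s)$ maps
\[
\Omega:=\{\Re s\le L,\ -T<\Im s\le\gamma(\Re s)\}
\]
holomorphically into the fluid and its surface, and the following hold in $\Omega$.
\begin{enumerate}[(i)]
\item $|\ep^{i+1}P^{(i)}|\le C\varrho^{i+1}$ for $i\le2$. Moreover
\[
P=\begin{cases}-p/(s-s_c)+\O(|s-s_c|^{\kappa-1}),&|s-s_c|\le1,\\ \O(e^{-\kappa|s|}),&|s-s_c|\ge1.\end{cases}
\]
\item $|J-1|+|\gamma|\le C\ep$ and $|\Im J|+|\gamma'|\le C\ep(1+|s|)^{-2}$. Also $|\ep^iJ^{(i)}|\le C\varrho^{i+1}$ for $i=1,2$, and $J-1$ decays exponentially as $\Re s\to-\infty$.
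\item On $\Re s=L$, write $Y:=(\gamma(L)-\Im s)/\ep$. There are a real number $J_+=1+\O(\ep)$ and a complex number $\omega$, with $|\omega|\asymp|A|$, such that
\[
J=J_++\omega e^{-Y}+o(|A|)+\O(e^{-\kappa L}),\qquad \ep J'=\O(|A|+e^{-\kappa L}),
\]
uniformly in $Y$.
\end{enumerate}
For any obstacles we may take $p=0$ and $T$ small. For a step without bodies we may take
\[
T=\min(1,h^3),\qquad p=\frac{2\sigma}{1+3\sigma}.
\]
\end{lemma}

The proof is in the Appendix. For a step, $s_c$ is the image of the protruding corner.

\subsection{Two waveless solutions}
Let $M$ be a large constant, and let $\Omega^\pm$ be the part of $\Omega$ where $\Im s\ge-T+M\ep$ and $\pm\Re s\ge0$. In these sets $\varrho\le1/M$.

Let $m_0$ be the root of $\Lambda(s,m_0)=0$ near $J$. By Lemma \ref{L:strip},
\[
m_0=J-i\ep PJ^2+\O(\varrho^2),\qquad\ep^im_0^{(i)}=\O(\varrho^{i+1})\quad(i=1,2).
\]
The corrected function $m_1:=m_0+\ep m_0'/\Lambda_m(s,m_0)$ therefore satisfies
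\[
m_1=m_0+\O(\varrho^2),\qquad\ep m_1'-\Lambda(s,m_1)=\O(\varrho^3).
\]
For $m$ and $\tilde m$ near $m_1$ we also have
\be\label{quot}
\frac{\Lambda(s,m)-\Lambda(s,\tilde m)}{m-\tilde m}=\frac{iJ}{m\tilde m}-\ep P
=\frac iJ-3\ep P+\O(\varrho^2+|m-m_1|+|\tilde m-m_1|).
\ee

\begin{lemma}\label{L:two}
If $M$ is large, then \eqref{ode} has solutions $m^\pm$ in $\Omega^\pm$ with $|m^\pm-m_1|\le C\varrho^2$. They are holomorphic in the interior and $C^1$ up to the boundary. At the lower right corner of $\Omega^+$ we have $m^+=m_1$. On the part of the free surface where $\Re s\le0$ we have $m^-=m$.
\end{lemma}

\begin{proof}
By \eqref{quot}, the equation for $\mu:=m^\pm-m_1$ has the form
\be\label{mu}
\ep\mu'=\left(\frac iJ-3\ep P\right)\mu+\O(\varrho^3+\varrho^2|\mu|+|\mu|^2).
\ee
We first solve it on the lower edge of $\Omega^\pm$. We integrate towards $\Re s=0$, starting with $\mu=0$ at $\Re s=-\infty$ or at $\Re s=L$.

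The propagator of the linear part is bounded in this direction. Indeed, $\Im J/\ep$ has a bounded integral, and the pole of $P$ contributes the factor $|s-s_c|^{3p}$, which decreases along the path. For $l\ge2$, the integral of $\varrho^l/\ep$ from the starting point to $s$ is at most $C\varrho(s)^{l-1}$.

Duhamel's formula therefore maps the set $|\mu|\le B\varrho^2$ into the set
\[
|\mu|\le C\big(1+(B+B^2)/M\big)\varrho^2,
\]
and its Lipschitz constant is $\O((1+B)/M)$. Choosing $B$ large and then $M$ large, we obtain a contraction.

Next we integrate upwards along vertical lines. With $\upsilon=\Im s$, equation \eqref{mu} gives
\[
\ep\,\partial_\upsilon|\mu|\le-\tfrac12|\mu|+C\varrho^3
\]
as long as $|\mu|\le B\varrho^2$. Since $\ep|\partial_\upsilon\varrho^2|\le2\varrho^3$, this bound persists up to the surface when $M$ is large. Local uniqueness for holomorphic differential equations shows that the resulting function solves \eqref{ode} along every path.

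Finally, on the surface the difference $\delta:=m-m^-$ solves
\[
\delta'=\Big(\frac{iJ}{\ep mm^-}-P\Big)\delta
\]
and tends to zero upstream. The functions $J-1$, $m-1$, $m^--1$, $P$ and $\gamma'$ are all integrable at $-\infty$. A nonzero solution would therefore have modulus bounded away from zero there, so $\delta=0$.
\end{proof}

Fix such an $M$, and put
\[
\Delta_\ep:=|m^--m^+|(s_c+iM\ep).
\]
Clearly $\Delta_\ep\le C$. This number controls the wave train.

\begin{proposition}\label{P:amp}
We have $|A|\le C\Delta_\ep\ep^{-3p}e^{-T/\ep}+Ce^{-\kappa L}$ and $|A|\ge c\Delta_\ep\ep^{-3p}e^{-T/\ep}-Ce^{-\kappa L}$.
\end{proposition}

\begin{proof}
Consider the path which goes up the line $\Re s=0$ from $s_c+iM\ep$ to the surface, and then follows the surface to $\Re s=L$. Put $\delta:=m^--m^+$ on the first part and $\delta:=m-m^+$ on the second. By Lemma \ref{L:two} these definitions agree at the junction. By \eqref{quot},
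\be\label{delta}
\delta'=\left(\frac i{\ep J}-3P+\O(\varrho^2/\ep)\right)\delta
\ee
on the first part. The same equation holds on the second part as long as $|\delta|\le\varrho^2$.

By Lemma \ref{L:strip}, the real part of the integral of the bracket over the first part is
\[
-T/\ep+3p\log(1/\ep)+\O(1).
\]
Over any portion of the second part it is $\O(1)$. Since $\varrho\ge c\ep^3$ on the path, a continuity argument shows that \eqref{delta} holds all the way. At the endpoint, therefore,
\be\label{end1}
|\delta|\asymp\Delta_\ep\,\ep^{-3p}e^{-T/\ep}.
\ee

We now compute $\delta$ at the endpoint in terms of $A$, omitting errors of size $\O(e^{-\kappa L})$. On the segment $\Re s=L$, equation \eqref{ode} reads
\[
\partial_Y(m^+-J_+)=\frac{(m^+-J_+)-(J-J_+)}{m^+},\qquad m^+=1+\O(\ep).
\]
This equation is stable as $Y$ decreases. At the lower end of the segment, where $Y\asymp1/\ep$, we have $m^+-J_+=m_1-J_+=\O(|A|)$. By Lemma \ref{L:strip}(iii), the value at $Y=0$ is
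\[
m^+-J_+=\int_0^\infty e^{-Y}\,\omega e^{-Y}\,dY+o(|A|)=\tfrac12\omega+o(|A|).
\]
On the other hand $f_0'$ is real there, so $m=|J|=J_++\Re\omega+o(|A|)$. Thus $\delta=\frac12\bar\omega+o(|A|)$. Comparison with \eqref{end1} finishes the proof.
\end{proof}

Taking $p=0$ and recalling \eqref{height}, we obtain Theorem \ref{main}(iii).

\subsection{The solvability condition at the corner}
Theorem \ref{step} follows from \eqref{height}, Proposition \ref{P:amp} and the next result, since $1-3p=(1-3\sigma)/(1+3\sigma)$.

\begin{proposition}\label{P:stokes}
If $p>0$, then $\liminf_{\ep\to0}\Delta_\ep>0$.
\end{proposition}

\begin{proof}
Suppose that $\Delta_\ep\to0$ along a sequence, and put $s=s_c+\ep t$. Then $J\to1$ and $\ep P\to-p/t$ locally uniformly for $\Im t\ge M$. By Lemma \ref{L:two} and \eqref{ode}, a subsequence of $m^\pm$ converges locally uniformly in the quadrants $\{\Im t\ge M,\ \pm\Re t\ge0\}$.

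The two limits solve the same differential equation and agree at $t=iM$. They therefore agree on the common edge of the quadrants. Together they form one holomorphic function $\mathsf m$ in the half-plane $\Im t>M$, with
\be\label{inner}
\tfrac12(\mathsf m^2)'-\frac pt\,\mathsf m^2=i(\mathsf m-1),\qquad|\mathsf m-1|\le\frac C{|t|}.
\ee

By the Paley--Wiener theorem,
\[
\mathsf m(t)=1+\int_0^\infty e^{ikt}\varphi(k)\,dk,\qquad e^{-Mk}\varphi\in L^2(0,\infty).
\]
We also have $1/t=-i\int_0^\infty e^{ikt}dk$. Substituting into \eqref{inner} gives, for almost every $k>0$,
\be\label{volterra}
(1-k)\varphi(k)=p+\frac k2(\varphi*\varphi)(k)+p\int_0^k(2\varphi+\varphi*\varphi),
\ee
where $(\varphi*\varphi)(k)=\int_0^k\varphi(k')\varphi(k-k')\,dk'$.

The right side of \eqref{volterra} is continuous. Hence $\varphi$ is continuous on $[0,1)$, and $\varphi(0)=p$. The imaginary part of $\varphi$ solves a homogeneous linear Volterra equation on $[0,1)$, so it vanishes there.

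If $\varphi\ge0$ on $[0,k]$, then the right side of \eqref{volterra} at $k$ is at least $p$. So $\varphi$ has no first zero in $[0,1)$, and
\[
\varphi(k)\ge\frac p{1-k}\qquad(0\le k<1).
\]
This contradicts $\varphi\in L^2(0,1)$.
\end{proof}

The point $k=1$ is the resonant frequency in the variable $t$. A waveless flow would require the right side of \eqref{volterra} to vanish there, and positivity rules this out.

\section{Discussion}

Theorem \ref{step} determines the exponential rate and the algebraic prefactor of the wave height, but not the limiting constant. The uniqueness in Theorem \ref{main} concerns flows in the class \eqref{class}; we do not exclude other solutions which oscillate strongly on the scale $\ep$.

The lower bound uses the fact that a single corner is nearest to the surface in the coordinate $s$. When two corners are equally near, their waves can interfere. Drag-free flows past special obstacles have been found numerically \cite{Fo}, and it would be interesting to construct them by refining Proposition \ref{P:amp} to keep track of phases.

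We have also left aside infinite depth and obstacles that pierce the surface. In the latter case the speed vanishes at the contact point and $a_0$ is unbounded, so Proposition \ref{P:lin} does not apply. The inner equation for a single-cornered hull has the form \eqref{inner}. This suggests that Proposition \ref{P:stokes} could be used to prove, at low speed, the conjecture of Vanden-Broeck and Tuck that such hulls are never waveless; see \cite{TCV}.

\appendix
\section{Proofs of Technical Estimates}

\begin{proof}[Proof of Lemma \ref{L:Q}]
Let $B\subset\St$ be the preimage of the bodies under $\Z$. Choose a neighborhood $\U$ of $B$ with compact closure in $\St$, and a cutoff $\vartheta\in C_c^\infty(\U)$ equal to one near $B$. For small $F$, the map $\Theta:=\mathrm{id}+\vartheta F$ is a diffeomorphism of $\St$. It carries the preimage of the bodies under $z$ onto $B$.

In the $w$-plane the stream function satisfies $\psi-\Im w\in H^1_0(\St)$ and is constant on each body. It is characterized by the condition $\int\nabla\psi\cdot\nabla\phi=0$ for all $\phi\in H^1_0(\St)$ which are constant on each body. This condition includes the absence of circulation.

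After the change of variables $\Theta$, this is a coercive problem on a fixed space. Its coefficient matrix is the identity outside $\U$, and by Cauchy's estimates it depends smoothly on $F$. The Lax--Milgram theorem gives a solution which depends smoothly on $F$ in $H^1$.

Outside $\U$ the function $\psi-\Im w$ is harmonic and vanishes on $\partial\St$. Reflection and separation of variables bound all its derivatives near $\R$ by $Ce^{-\pi|\xi|}$ times its $H^1$ norm. This proves the smoothness claims.

Testing with $\phi=\max(\psi,0)$ shows that $\psi\le0$. Hopf's lemma then gives $Q[0]>0$, and $Q[0]\to1$ at both ends.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:exp}]
(a) We have $X-\xi=\O(\ep(1+|\xi|))$, and the $X$-derivatives of $\Psi$ decay exponentially. Hence $\Psi_v+a_0=\O(\ep)$ in $H^r(l,l+1)$, uniformly in $l$. The remaining terms of \eqref{DG} carry a factor $\ep$ and lose at most one derivative. The only one that can grow is $\Cc\dot v$, and it is multiplied by $\Psi_X=\O(e^{-3|\xi|})$.

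(b) Put $v_1:=v_0+(v_+-v_0(+\infty))\chi$. Its limits solve the limiting equations exactly, so $\G(v_1)$ is a smooth function of $\ep$ with values in $H^r_2$. This function vanishes at $\ep=0$, so $\|\G(v_1)\|_{r,2}\le C\ep$.

Define $v_{l+1}:=v_l+\G(v_l)/a_0$. By part (a),
\[
\|\G(v_{l+1})\|_{r,2}\le C\ep\|\G(v_l)\|_{r+1,2}.
\]
Take $v_a:=v_{2N}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:stokes}]
Substitute $v=v_++\mathsf p(\lambda\xi/\ep)$ into $\G_+=0$, with $\mathsf p$ even and $2\pi$-periodic. On the mode $\cos l\theta$, the operator $\ep\K$ acts as multiplication by $\lambda l\coth(\lambda l/\ep)$, which equals $\ep$ when $l=0$. For $\lambda$ near $h^3$ we obtain a map of $(\mathsf p,\lambda)$ from $H^{r+1}_{\rm per}\times\R$ to $H^r_{\rm per}$. It is smooth, with bounds uniform in $\ep$.

Its linearization at $\mathsf p=0$ and $\lambda=\ep k_+$ has the eigenvalues $l_+(lk_+)$. These vanish for $l=1$ and have modulus at least $c(1+l)$ for all other $l\ge0$. The $\lambda$-derivative of the eigenvalue for $l=1$ tends to $1$ as $\ep\to0$.

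Write $\mathsf p=|A|(\cos+\tilde{\mathsf p})$ with $\tilde{\mathsf p}$ orthogonal to $\cos$, and divide the equation by $|A|$. The implicit function theorem then applies with uniform constants. It gives $\tilde{\mathsf p}=\O(|A|)$ and $\lambda-\ep k_+=\O(|A|)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:quad}]
Put $V:=R+\chi\Phi_A$ and $\rho:=\|R\|_{r,1}+|A|$, so that $\|V\|_{r,*}\le C\ep^{-r}\rho$. Let $\mathcal E$ and $\mathcal E_+$ be the quadratic Taylor remainders of $\G$ at $v_a$ and of $\G_+$ at $v_+$. The equation for the Stokes wave reads
\[
\L_+(\Phi_A-\Phi^0_A)+\mathcal E_+(\Phi_A)=0.
\]
Therefore
\[
\N+\G(v_a)=-\big(\mathcal E(V)-\chi\mathcal E_+(\Phi_A)\big)-(\L\chi-\chi\L_+)(\Phi_A-\Phi_A^0).
\]

By Lemma \ref{L:stokes}, the function $\Phi_A-\Phi_A^0$ and its first $r$ derivatives are $\O(\ep^{-r-1}|A|^2(1+|\xi|))$. We have
\[
\L\chi-\chi\L_+=(\L-\L_+)\chi+[\L_+,\chi].
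\]
By \eqref{LL} and the decay of the kernel of $\K$, the last term in the formula for $\N+\G(v_a)$ is $\O(\ep^{-r-1}|A|^2)$ in $H^{r-1}_1$.

The contribution of $Q$ to $\mathcal E(V)$ is $\O(\|V\|_{r,*}^2)$ in $H^{r-1}_1$, by Lemma \ref{L:Q}. The rest of $\mathcal E(V)$ is an average of second derivatives of $\Psi$, each multiplied by two of the factors $V$, $\ep\K V$, $\ep V'$ and $\ep\Cc V$. We estimate these terms in three groups.

First, the terms containing $\Cc V$ have coefficients of size $\O(e^{-3|\xi|})$. They are therefore $\O(\ep^{-2r}\rho^2)$ in $H^{r-1}_1$.

Second, on $\xi<0$ each of $V$, $\K V$ and $V'$ is $\O(\ep^{-r}\rho)$ in $H^{r-1}_1$. The same bound as before holds for the remaining terms there, and also for $\chi\mathcal E_+(\Phi_A)$.

Third, on $\xi>0$ we compare each remaining term with the corresponding term of $\mathcal E_+(\Phi_A)$. The coefficients differ by $\O(1)$ in $H^{r-1}_1$, and the factors differ by $\O(\ep^{-r}\rho)$ in that space. So the difference is again $\O(\ep^{-2r}\rho^2)$.
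\end{proof}

\begin{proof}[Proof of Lemma \ref{L:strip}]
Write $\zeta:=\Z^{-1}(z)$.

\emph{General obstacles.} The function $f_0'$ is holomorphic near the lid and positive on it, and it converges exponentially at both ends. So for small $T$, the coordinate $s$ maps a neighborhood of the lid, at a positive distance from the obstacles, conformally onto $\{|\Im s|<2T\}$. This gives (i) with $p=0$.

\emph{The step.} Here $f_0'=1/\Z'(\zeta)$, and $s=\int\Z'^3\,d\zeta$ is holomorphic in all of $\St$. We treat the case $h<1$ and put $T:=h^3$; the case $h>1$ is its mirror image.

On the flat parts of the bed $\Z'$ is positive. Hence $\Im s=-1$ on the upstream part and $\Im s=-T$ on the downstream part. On the ramp $\arg\Z'=\pi\sigma$. Let $\zeta_0$ and $\zeta_c$ correspond to the foot and the top of the ramp. Near these points $\Z'$ equals $(\zeta-\zeta_0)^{-\sigma}$ and $(\zeta-\zeta_c)^{\sigma}$ respectively, times nonvanishing holomorphic functions. We normalize $s$ so that $s(\zeta_c)=s_c$.

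From each point of the lid, follow the trajectory of
\[
\frac{d\zeta}{dt}=-i\Z'(\zeta)^{-3}.
\]
Along it $\Re s$ is constant and $\Im s=-t$. We claim that for $0<t\le T$ it can reach $\partial\St$ only on the closed downstream part of the bed, and hence only at $t=T$.

It cannot reach the lid or the upstream part of the bed, because of the values of $\Im s$ there. It cannot reach the ends of $\St$, where $s$ is unbounded. It remains to exclude $\zeta_0$ and the open ramp.

If $\sigma<1/3$, then $\Im s$ increases strictly along the ramp from $-1$ to $-T$, which excludes both. If $\sigma\ge1/3$, then $|s|\to\infty$ at $\zeta_0$. On the open ramp the vector field is regular, with imaginary part
\[
-|\Z'|^{-3}\cos3\pi\sigma\ge0.
\]
It points into $\St$ for $\sigma<1/2$ and is tangent to the boundary for $\sigma=1/2$, so no trajectory arrives there from inside. This proves the claim.

Thus $\zeta(s)$ is holomorphic in $-T<\Im s<0$. It extends holomorphically across the lower edge, except where a trajectory ends at $\zeta_c$. That can happen only at $s_c$.

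The set of positive values of $\Re s$ whose trajectories end on the bed is open, relatively closed, and contains all large values. It is therefore all of $(0,\infty)$. Consequently, near $s_c$ the function $\zeta(s)$ is the branch of the local inverse which is adjacent to the downstream bed.

The function $s-s_c$ equals $(\zeta-\zeta_c)^{1+3\sigma}$ times a nonvanishing holomorphic function. So $\zeta-\zeta_c$ is a holomorphic function of $(s-s_c)^{1/(1+3\sigma)}$ with a simple zero. Hence $f_0'^2$ equals $(s-s_c)^{-p}$ times a nonvanishing holomorphic function of the same variable, where $p=2\sigma/(1+3\sigma)$. Together with the exponential convergence of $\Z'$ at the ends, this proves (i).

In both cases we also have
\be\label{chain}
|\partial_s^i\zeta|\le C(1+|s-s_c|^{-i})\qquad(i=1,2).
\ee

\emph{The function $J$.} Let $W_F'$ be the complex velocity in the $w$-plane; it equals one if there are no bodies. With $\zeta=w+F(w)$,
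\[
J=\left(\frac{W_F'(w)}{(1+F'(w))\,W_0'(\zeta)}\right)^2.
\]
By Lemma \ref{L:Q}, the quotient $W_F'(w)/W_0'(\zeta)$ equals $1+\O(\ep e^{-2|\Re w|})$, with derivatives, in the region under consideration.

By \eqref{ansatz} and \eqref{ball}, the following bounds hold in the closed strip, together with two derivatives:
\[
F'=\begin{cases}\O(\ep e^{-|\Re w|/2}),&\Re w\le0,\\ \ep v_++\O(\ep e^{-|\Re w|/2}+\ep^8),&\Re w\ge0.\end{cases}
\]
As a function of $\zeta$, therefore, $J$ obeys the same bounds with the limits $1$ and $J_+:=(1+\ep v_+)^{-2}$. Downstream we have $|s|\le C\ep^{-2}$ in $\Omega$, so $\ep^8\le C\ep(1+|s|)^{-3}$. Part (ii) now follows from \eqref{chain} and the parametrization $\zeta=\xi+F(\xi)$ of the surface.

On $\Re s=L$ all localized terms are $\O(e^{-\kappa L})$, after decreasing $\kappa$ if necessary. Up to such terms, Lemma \ref{L:stokes} gives
\[
F'=\ep v_++\ep k|A|\,\frac{\cos(k(w+i)+\arg A)}{\sinh k}+\O(|A|^2),\qquad k=k_{|A|}.
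\]
The middle term equals $\ep k\bar Ae^{-ikw}+o(|A|)$, uniformly in $\St$. Along the segment we have $dw/ds=h^{-3}+\O(\ep)$, and $\ep k=h^3+\O(\ep)$. Hence $e^{-ikw}$ is a unimodular constant times $e^{-Y}+\O(\ep)$. This proves (iii), with $|\omega|=(2h^3+o(1))|A|$.
\end{proof}

\end{document}
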